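# A short proof of blow-up for the supercritical defocusing scalar wave equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shao, Wei and Zhang proved that the real-valued equation $\partial_t^2u-\Delta u+u^p=0$ blows up from smooth compactly supported data for every $d\ge4$ and all large odd $p$. We give a short, self-contained proof. One multiplier estimate and a duality argument replace their Floquet analysis, analytic energy estimates and averaging. The proof also removes their analytic-radius hypothesis, so known Euler profiles give real-valued blow-up in every dimension $d\geq4$ for $p=7$ and for all odd $p\ge29$.

## 1. Introduction

Let $p\ge3$ be odd, and consider real-valued solutions $u(t,y)$, $y\in\mathbb R^d$, of
$$\Box u+u^p=0,\qquad \Box=\partial_t^2-\Delta. \tag{1}$$
We say that *blow-up occurs* for $(d,p)$ if some data in $C_c^\infty(\mathbb R^d;\mathbb R)^2$ admit no smooth solution on $[0,\infty)\times\mathbb R^d$.

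**Theorem 1** (Shao–Wei–Zhang [SWZ3, Theorem 1.4]). *There is $p_0$, independent of $d$, such that blow-up occurs for every $d\ge4$ and every odd $p\ge p_0$. For $d\in\{4,5\}$ the data can be chosen radial.*

### Previous results

Tao [T] proved blow-up for certain defocusing wave systems. Merle, Raphaël, Rodnianski and Szeftel [MRRS] proved it for the defocusing Schrödinger equation, using imploding Euler flows. For the complex-valued version of (1), Shao, Wei and Zhang [SWZ1, SWZ2] treated $d=4$, $p\ge29$ and $d\ge5$, $p\ge17$, and Buckmaster and Chen [BC] treated $(d,p)=(4,7)$.

In the real case, Cadiot, Ionescu and Palasek [CIP] gave a computer-assisted proof for $p=3$, $d\ge9$, for $p=5$, $d\ge7$, and for $p=7$, $d\ge6$. The only earlier proof of Theorem 1 that we know is [SWZ3], where $p_0$ is not explicit.

### What is new

Put $k=d-1$, $\varepsilon=4/(p-1)$, and
$$P(Z,v)=Z\Big(1-Z^2-\varepsilon\frac{(Z-v)^2}{1-v^2}\Big),\qquad Q(Z,v)=(1+\varepsilon)\beta Z(1-v^2)-kv(1-Zv).$$
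The equation $Pv'=Q$ describes self-similar relativistic Euler flows [SWZ1]. A *profile* consists of numbers $\beta>1$, $Z_*>1$ and an odd real-analytic solution $v:[-Z_*,Z_*]\to(-1,1)$ of this equation such that:

- **(P1)** $v'(0)<1$, and $v<Z$ and $Zv<1$ on $(0,Z_*]$;
- **(P2)** $P(Z,v(Z))$ has exactly one zero $Z_1$ in $(0,Z_*]$, and this zero is simple.

**Theorem 2.** *Let $d\ge4$ and let $p\ge3$ be odd. If a profile exists, then blow-up occurs for $(d,p)$, with radial data.*

The corresponding statement [SWZ3, Theorem 1.1] also requires the radius of analyticity of the profile to be large compared with a Floquet growth constant. Removing that hypothesis gives the following new cases.

**Corollary 3.** *Blow-up occurs for $d\ge4$ when $p=7$ or $p\ge29$ is odd, and for $d\ge5$ when $p\ge17$ is odd.*

The difficulty in the real case is that the linearized operator $L$ has a large potential, periodic in a fast phase $\theta$. Its Cauchy problem is subject to parametric resonance. In [SWZ3] this is controlled by frequency-dependent matrix multipliers, a scattering estimate uniform in $p$, analytic norms with a moving radius, averaging, and quantitative bounds on the profile.

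We do not solve a Cauchy problem for $L$. Any smooth, rapidly decaying solution of $Lw=g$ near the light cone will do. To produce one, it is enough to have an estimate for compactly supported functions. That estimate comes from a multiplier whose main part is *tangent to the level sets of $\theta$*, and hence does not differentiate the oscillating potential (Section 4). Only qualitative facts about the profile are then needed, and they follow from a normal form at the sonic point (Section 2).

### Credit and tools

The ansatz $\rho f(\theta)$, the idea of perturbing the profile from $(\varepsilon,\beta)=(0,k/2-1/3)$, and the frame behind the variables $(\psi,\Pi)$ below are from [SWZ3]. The expansion to infinite order, with logarithms obtained from a meromorphic family, follows [SWZ2]. Two-scale expansions of this kind go back to Whitham and Luke. Sideways energy estimates and solvability by duality are familiar from control theory and from Hörmander's work on local solvability.

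Theorems 1 and 2 use no result from the blow-up papers above. We quote only classical tools, chiefly the analytic unstable manifold theorem, the Poincaré–Dulac theorem, the analytic Fredholm theorem and Borel's lemma.

## 2. Profiles exist for large $p$

We use the Poincaré–Dulac theorem with parameters [Br; see also A] in the following form. Suppose that an analytic family of planar vector fields has, at one parameter value, a stable node with eigenvalue ratio $3$. Then, for nearby parameters, there are analytic coordinates $(\xi,\eta)$ near the node, depending analytically on the parameters, in which the field is
$$\dot\xi=-a\xi,\qquad \dot\eta=-a(R\eta-\alpha\xi^3). \tag{2}$$
Here $a>0$, $R$ and $\alpha$ are analytic in the parameters, and $R$ is near $3$. By direct substitution, the cubic $\eta=c\xi^3$ is invariant exactly when $(R-3)c=\alpha$.

**Proposition 4.** *For each $d\ge4$, a profile exists for all sufficiently small $\varepsilon>0$.*

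*Proof.* Consider $(\dot Z,\dot v)=(P,Q)$ for $(\varepsilon,\beta)$ near $(0,\beta_0)$, where $\beta_0=k/2-1/3>1$. The origin is a saddle with eigenvalues $1$ and $-k$. Its unstable manifold is an analytic graph $v(Z)$, odd by symmetry, with $v'(0)=(1+\varepsilon)\beta/d<1$. It depends analytically on $(\varepsilon,\beta)$. Let $\Gamma$ be its branch in $Z>0$. On the diagonal $0<v=Z<1$ we have $P>0>Q$, so $\Gamma$ stays below the diagonal.

*The case $\varepsilon=0$.* The line $Z=1$ is invariant, and $Q(1,v)=(k-\beta)(1-v)(v_1-v)$, where $v_1=\beta/(k-\beta)\in(0,1)$. For $0<Z<1$,
$$P>0,\qquad Q(Z,0)>0,\qquad Q(Z,v_1)=kv_1(Z-1)<0.$$
Hence $\Gamma$ stays in $(0,1)\times(0,v_1)$ and converges to $N=(1,v_1)$. The linearization at $N$ is
$$\begin{pmatrix}-2&0\\ kv_1&-(k-2\beta)\end{pmatrix}.$$
So $R=2/(k-2\beta)$, and $R-3$ has a simple zero at $\beta_0$. The slow eigendirection is vertical. The fast one has negative slope, so $\Gamma$ does not lie on the fast curve $\xi=0$ of (2).

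*Choice of $\beta$.* Intersect $\Gamma$ with a fixed vertical line slightly to the left of $N$. Let $c(\varepsilon,\beta)$ be the value of $\eta/\xi^3$ at the intersection point. It is analytic near $(0,\beta_0)$.

For $\varepsilon=0$, the line $Z=1$ is an analytic graph $\eta(\xi)$ satisfying $\xi\eta'=R\eta-\alpha\xi^3$. Comparing Taylor coefficients shows that it is a cubic $\eta=c_1(\beta)\xi^3$ with $(R-3)c_1=\alpha$. Also $c\ne c_1$, because $\Gamma$ does not meet this line. Thus, at $\varepsilon=0$, the function
$$(R-3)c-\alpha=(R-3)(c-c_1)$$
has a simple zero at $\beta_0$. The implicit function theorem gives an analytic $\beta(\varepsilon)$ along which $(R-3)c=\alpha$. For these parameters, $\Gamma$ continues through the node as the invariant analytic curve $\eta=c\xi^3$.

*The curve is a graph over $Z$.* Let $v_\varepsilon$ be the $v$-coordinate of the node. Near the node, write the curve as $Z=\mathcal Z_\varepsilon(s)$, where $s=v-v_\varepsilon$. Since $c\ne c_1$, we have $\mathcal Z_0(s)=1+bs^3+O(s^4)$ with $b\neq0$. In fact $b>0$, since $\Gamma$ arrives from $Z<1$, $v<v_1$.

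At the node, the tangent to the curve is the slow eigenvector. There $-P_Z-a=\frac43+O(\varepsilon)$ and $P_v=2\varepsilon(1+v_1)^{-2}+O(\varepsilon^2)$. Hence
$$\mathcal Z_\varepsilon'(0)=\frac{P_v}{-P_Z-a}=b'\varepsilon+O(\varepsilon^2),\qquad b'>0.$$
By analyticity,
$$\mathcal Z_\varepsilon'(s)=\varepsilon\big(b'+O(|\varepsilon|+|s|)\big)+s^2\big(3b+O(s)\big).$$
Fix a small $s_0>0$. For all small $\varepsilon>0$ we then have $\mathcal Z_\varepsilon'>0$ on $[-s_0,s_0]$ and $\mathcal Z_\varepsilon(s_0)>1$. On this arc, $Q=-a\xi\,dv/d\xi$ has a single zero, which is simple. The same is therefore true of $P=\mathcal Z_\varepsilon'Q$.

On the part of $\Gamma$ between the origin and this arc, $P/Z>0$ by continuity from $\varepsilon=0$. The whole curve is thus an analytic graph $v(Z)$ extending beyond $Z=1$. It satisfies (P1) and (P2) if $Z_*>1$ is close to $1$. ∎

## 3. An approximate solution

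Fix $d\geq 4$, $p$ and a profile. We reverse time and put the singularity at $(t,y)=(0,0)$. Write
$$r=|y|,\qquad Z=r/t,\qquad h=t^{\beta-1},\qquad \Omega=\{0<t<t_0,\ r<Z_*t\},$$
where $t_0$ is small. Put $\langle a,b\rangle=a_tb_t-\nabla a\cdot\nabla b$. A function on $\Omega$ is *flat* if it and all its derivatives are $O(t^N)$ for every $N$.

Let $f$ be the periodic solution of $f''+f^p=0$ with $f(0)=1$, $f'(0)=0$. Put $V=pf^{p-1}$. Then
$$\tfrac{p+1}2f'^2-ff''=1,\qquad f'''=-Vf',\qquad Vf=-pf''. \tag{3}$$
In particular, $f'^2\le2/(p+1)\le1/2$ and $0\le V\le p$.

Given a phase $\theta$ with $\langle\theta,\theta\rangle>0$, define
$$\mu=\langle\theta,\theta\rangle^{1/2},\qquad \rho=\mu^{2/(p-1)},\qquad \mathcal M(\theta)=\Box\theta+\varepsilon\langle\log\mu,\theta\rangle.$$
Let $A(\vartheta;t,y)$ have the same period in $\vartheta$ as $f$, and put $U=\rho A(\theta;t,y)$. The chain rule gives $\Box U+U^p=\rho^p\mathcal E|_{\vartheta=\theta}$, where
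$$\mathcal E=A''+A^p+\mu^{-2}\big[\mathcal M(\theta)A'+2\langle\theta,A'\rangle+\rho^{-1}\Box(\rho A)\big]. \tag{4}$$
Here primes denote $\partial_\vartheta$, and the other derivatives are taken at fixed $\vartheta$.

The leading phase is
$$\theta_0=t^{1-\beta}\exp\Big((\beta-1)\int_0^Z\frac{v(s)\,ds}{1-sv(s)}\Big).$$
It satisfies $\partial_t\theta_0=-(\beta-1)\theta_0/(t(1-Zv))$ and $\partial_r\theta_0=-v\,\partial_t\theta_0$. With $\nu=-\partial_t\theta_0/(t(1-Zv))$, a further differentiation gives
$$(\partial_t^2,\ \partial_t\partial_r,\ \partial_r^2,\ r^{-1}\partial_r)\,\theta_0=\nu\Big(\beta+Z^2v',\ -\beta v-Zv',\ \beta v^2+v',\ \frac{v(1-Zv)}Z\Big).$$
Consequently
$$\mathcal M(\theta_0)=\Big[\Box+\frac{\varepsilon}{1-v^2}\big(\partial_t^2+2v\,\partial_t\partial_r+v^2\partial_r^2\big)\Big]\theta_0=\frac\nu Z(Q-Pv')=0. \tag{5}$$

Let $\mu_0,\rho_0$ correspond to $\theta_0$. The linearization of $\mathcal M$ at $\theta_0$ is
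$$\mathcal Ag=\Box g+\varepsilon\langle\log\mu_0,g\rangle+\varepsilon\big\langle\mu_0^{-2}\langle\theta_0,g\rangle,\theta_0\big\rangle.$$
On radial functions it differs from the bracket in (5) only by first-order terms. Let $\mathcal R$ be the ring of polynomials in $\log t$ whose coefficients are even real-analytic functions of $Z\in[-Z_*,Z_*]$.

**Lemma 5.** *For every real $s_0$, the map $\mathcal A:t^{s_0}\mathcal R\to t^{s_0-2}\mathcal R$ is onto.*

*Proof.* It suffices to reach $t^{s_0-2}(\log t)^jg(Z)$. We have $\mathcal A(t^s\Psi(Z))=t^{s-2}\mathcal A_s\Psi$, where
$$\mathcal A_s=-\frac PZ\partial_Z^2+\Big(-2s\Big[Z+\varepsilon\frac{Z-v}{1-v^2}\Big]+b_1-\frac kZ\Big)\partial_Z+s^2\Big[1+\frac\varepsilon{1-v^2}\Big]+sb_0.$$
Here $P=P(Z,v(Z))$. The functions $b_1$ (odd) and $b_0$ (even) are analytic and independent of $s$.

In the variable $X=Z^2$, the coefficients are holomorphic near $[0,Z_*^2]$. By (P2), the leading coefficient $-4ZP$ has exactly two zeros there, $X=0$ and $X=Z_1^2$, and both are simple. Take a closed elliptical neighbourhood of this interval, so thin that it contains no further zeros and that the coefficients and $g$ are holomorphic on it. Let $\mathcal H^i$ be the space of $C^i$ functions on this set that are holomorphic in its interior.

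The map $\partial_X^2:\mathcal H^2\to\mathcal H^0$ has index $2$. Multiplication by the leading coefficient has index $-2$, and the lower-order terms are compact. So $\mathcal A_s:\mathcal H^2\to\mathcal H^0$ is Fredholm of index $0$.

For large negative $s$, it is injective. Indeed, suppose that a real solution of $\mathcal A_s\Psi=0$ has a positive maximum over $[0,Z_1]$. At a maximum point, the second-order term is nonnegative and the zeroth-order term is positive. The first-order term is also nonnegative:

- in $(0,Z_1)$ it vanishes;
- at $0$ it equals $-k\Psi''(0)\ge0$;
- at $Z_1$ its coefficient is positive and $\Psi'\ge0$.

This is a contradiction. Applying the argument to $\pm\Psi$ gives $\Psi=0$ on $[0,Z_1]$, and hence everywhere.

By the analytic Fredholm theorem, $\mathcal A_s^{-1}$ is meromorphic in $s\in\mathbb C$. The real part of
$$j!\,\operatorname{Res}_{s=s_0}\frac{t^s\mathcal A_s^{-1}g}{(s-s_0)^{j+1}}$$
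lies in $t^{s_0}\mathcal R$ and is the required preimage. ∎

**Proposition 6.** *There are smooth radial functions $\theta$ and $U$ on $\Omega$ such that $F=\Box U+U^p$ is flat and*
$$\partial_{t,y}^\alpha(\theta-\theta_0)=O(t^{-|\alpha|})\ \text{ for all }\alpha,\qquad U=\rho\,\big(f(\theta)+O(h^2)\big). \tag{6}$$

*Proof.* We solve $\mathcal E=0$ in formal series
$$\theta=\theta_0+\sum_{j\ge1}h^j\theta_j,\qquad A=f+\sum_{j\ge2}h^jA_j.$$
Here $\theta_j\in\mathcal R$, and each $A_j$ is a finite sum of smooth periodic functions of $\vartheta$ with coefficients in $\mathcal R$. Since $th\mu_0$ is a positive even analytic function of $Z$, the expression (4) is a power series in $h$ with coefficients of the same type.

The operator $\partial_\vartheta^2+V$ is self-adjoint on periodic functions. Its kernel is spanned by $f'$, since the second solution $f+\frac{p-1}2\vartheta f'$ is not periodic. Its range is therefore the orthogonal complement of $f'$.

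For $(\theta,A)=(\theta_0,f)$, equation (5) shows that $\mathcal E$ is $h^2f$ times a function of $Z$. Modulo terms of order $h^{n+1}$ and higher, (4) gives two rules:

- adding $h^nA_n$ to $A$, where $n\ge2$, adds $h^n(\partial_\vartheta^2+V)A_n$ to $\mathcal E$;
- adding $h^{n-2}\theta_{n-2}$ to $\theta$, where $n\ge3$, adds $\mu_0^{-2}\mathcal A(h^{n-2}\theta_{n-2})f'$ to $\mathcal E$.

By Lemma 5, the latter term can be any element of $h^n\mathcal Rf'$.

Since $f\perp f'$, the error of order $h^2$ is removed by an $A_2$ that contains no logarithm. For each $n\ge3$ in turn, remove the $f'$ component of the error of order $h^n$ by choosing $\theta_{n-2}$, and remove the rest by choosing $A_n$. Borel's lemma gives smooth radial $\theta$ and $A$ that have these expansions as $t\to0$, together with all derivatives. The conclusions follow. ∎

We multiply $U$ by a cutoff in $Z$ and decrease $Z_*>1$. Then Proposition 6 still holds on $\Omega$, and $U$ is defined on $(0,t_0)\times\mathbb R^d$, with every derivative bounded by a power of $1/t$. Put
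$$W=pU^{p-1},\qquad L=\Box+W.$$
By (6), on $\Omega$ we have
$$\mu\asymp|\theta_t|\asymp(th)^{-1},\qquad \theta_r=(-v+O(h))\theta_t,\qquad W=\mu^2\big(V(\theta)+O(h^2)\big). \tag{7}$$

## 4. The estimate

Let $\lambda:\mathbb R\to[\lambda_0,\infty)$ be smooth and nonincreasing, with $|\lambda'|\le1$ and $\lambda(x)\to\infty$ as $x\to-\infty$. Put
$$m(x)=\exp\int_0^x\lambda,\qquad \omega(t)=m(\log t)^{1/2}.$$
Then $\omega$ is increasing and $\omega=O(t^N)$ for every $N$. For each real $b$, the function $t^b\omega$ is increasing near $0$. Below, $L^2H^s$ means $L^2((0,t_0);H^s(\mathbb R^d))$.

**Proposition 7.** *There is $\lambda_0\geq1$ with the following property. For each such $\lambda$ there is $a>0$ such that, for all small $t_0$ and all real radial $\varphi\in C_c^\infty(\Omega)$,*
$$\|t^a\omega\varphi\|_{L^2H^1}\le\|t^{-a}\omega L\varphi\|_{L^2L^2}. \tag{8}$$

*Proof.* In Steps 1–5, implicit constants do not depend on $\lambda$ or $t_0$.

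**Step 1. Coordinates.** For small $\delta>0$, put
$$x=\log t+\int_0^Z\frac{ds}{s-v(s)+\delta},\qquad\text{so that}\qquad x_r\asymp t^{-1},\quad x_t=(\delta-v)x_r.$$
The level curves of $x$ have velocity $v-\delta$, so they almost follow the fluid. By (7), the Jacobian
$$J=\theta_tx_r-\theta_rx_t=\theta_tx_r\big(1-v^2+\delta v+O(h)\big)$$
does not vanish. Thus $(\theta,x)$ are local coordinates in the $(t,r)$ plane, with
$$\partial_\theta=J^{-1}(x_r\partial_t-x_t\partial_r),\qquad \partial_x=J^{-1}(\theta_t\partial_r-\theta_r\partial_t).$$
Both $\partial_x$ and $h^{-1}\partial_\theta$ are combinations of $t\partial_t$ and $t\partial_r$ with bounded coefficients. Since $Zv<1$, the derivative $Z_x=(\theta_t+Z\theta_r)/(tJ)$ is positive and $Z_x\asymp1$.

Define
$$G=-\frac{\langle x,x\rangle}{\mu^2}\asymp h^2,\qquad c=\frac{\langle\theta,x\rangle}{\mu^2}=O(h),\qquad D=\frac{(d-3)x_r}{\mu^2r}\asymp\frac{h^2}Z.$$
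Both $G$ and $D$ are positive. Also $G_x=O(h^2)$, $G_\theta=O(h^3)$, $c_x=O(h)$ and $c_\theta=O(h^2)$. Since
$$\frac{c^2}G=\frac{\delta^2}{(1-v^2)(1-(v-\delta)^2)}+O(h),$$
we can fix $\delta$ so that, for small $t_0$,
$$16(p+1)c^2\le G. \tag{9}$$

**Step 2. Conjugation.** We have $r^{d-2}\Box r^{2-d}=\Box'$, where $\Box'=\partial_t^2-\partial_r^2+\frac{d-3}r\partial_r$. Choose $\gamma=t^s\exp g(Z)$ with
$$\Box'\theta_0+2\langle\log\gamma,\theta_0\rangle=0.$$
This is the equation $(Z-v)g'=s+t\Box'\theta_0/(2\partial_t\theta_0)$. Its right side is an even smooth function of $Z$, and we choose $s$ so that it vanishes at $0$. By (P1), there is an even smooth solution $g$.

Put $z=r^{d-2}\varphi/\gamma$. The chain rule gives
$$\begin{aligned}\gamma^{-1}r^{d-2}\Box\varphi={}&\mu^2(z_{\theta\theta}+2cz_{\theta x}-Gz_{xx})+\big(\Box'\theta+2\langle\log\gamma,\theta\rangle\big)z_\theta\\&+\big(\Box'x+2\langle\log\gamma,x\rangle\big)z_x+\gamma^{-1}(\Box'\gamma)z.\end{aligned}$$
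By (6) and the choice of $\gamma$, the coefficients of $z_\theta$ and $z$ are $O(t^{-2})$. The coefficient of $z_x$ is $\mu^2D+O(t^{-2})$. Set
$$q=z_\theta+2cz_x,\qquad H=q_\theta+Vz,\qquad \mathcal Pz=H-(Gz_x)_x+Dz_x,$$
where $V$ and $f$ are from now on evaluated at $\theta$. By (7),
$$\mu^{-2}\gamma^{-1}r^{d-2}L\varphi=\mathcal Pz+O(h^2)\big(|z|+|z_x|+|z_\theta|\big). \tag{10}$$

Unmarked integrals below are over $\{0<t<t_0,\ 0<r<Z_*t\}$, with the measure $d\theta\,dx=|J|\,dt\,dr$. Since $d\ge4$, the functions $z/Z$, $z_x$ and $z_\theta$ vanish at $r=0$. So our integrations by parts produce no boundary terms.

**Step 3. A pointwise identity.** The multiplier $z_x$ produces the indefinite density $z_\theta^2-Vz^2$. To handle it, put
$$\psi=\tfrac{p+1}2f'z-fq,\qquad \Pi=f'q-f''z.$$
By (3),
$$z=f'\psi+f\Pi,\qquad q=f''\psi+\tfrac{p+1}2f'\Pi,$$
$$\psi_\theta=\tfrac{p-1}2\Pi-fH-(p+1)cf'z_x,\qquad \Pi_\theta=f'H+2cf''z_x.$$
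Therefore
$$(\psi\Pi)_\theta=\tfrac{p-1}2\Pi^2+(z-2f\Pi)H+2cz_x\big(q-(p+1)f'\Pi\big).$$
Subtract this from $(zq)_\theta=z_\theta q+zH-Vz^2$. The result is
$$z_\theta^2-Vz^2+2f\Pi H=\mathcal Q+(zq-\psi\Pi)_\theta, \tag{11}$$
where
$$\mathcal Q=\tfrac{p-1}2\Pi^2+4c^2z_x^2-2(p+1)cf'z_x\Pi\ \ge\ \tfrac12\Pi^2-\tfrac14Gz_x^2. \tag{12}$$
The inequality uses $p\ge3$, $f'^2\le2/(p+1)$ and (9).

**Step 4. Cutoff and Hardy inequalities.** We use (11) only away from a thin layer at the axis, and we keep a small part of $z_\theta^2$ everywhere. Put
$$\kappa=h^2+(1-h^2)\exp(-Zh^{-3/4}),\qquad \chi=1-\kappa.$$
Then $0\le\chi\le1$, and
$$h^2\le\kappa\le h^2+6h^{9/4}Z^{-3},\qquad \chi/Z+|\chi_x|\lesssim h^{-3/4},\qquad |\chi_\theta|\lesssim h^{1/4}\kappa. \tag{13}$$
Write $m=m(x)$ and $\lambda=\lambda(x)$. Since $\lambda\le\lambda(0)+|x|$ and $x=\log t+O(1)$, we have $\lambda\le h^{-1/8}$ for small $t_0$. Define
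$$I=\int m\Big[\lambda\big(\Pi^2+h^2z_x^2+\kappa z_\theta^2\big)+\frac{h^2}Zz_x^2\Big],\qquad \sigma=\lambda_0^{-1}+h(t_0)^{1/8}.$$

For large $\lambda_0$, the identity $\int\partial_x(m\lambda^2h^2z^2)=0$ and Cauchy–Schwarz give
$$\int m\lambda^3h^2z^2\lesssim\int m\lambda h^2z_x^2.$$
Similarly, $\int\partial_x(mh^2Z^{-2}z^2)=0$ and $Z_x\asymp1$ give
$$\int mh^2Z^{-3}z^2\lesssim\int mh^2\big(Z^{-1}z_x^2+\lambda Z^{-2}z^2\big).$$
Use $\lambda Z^{-2}\le\tau Z^{-3}+\tau^{-2}\lambda^3$ with a small constant $\tau$, and then (13). We obtain
$$\int mh^2(\lambda^3+Z^{-3})z^2\lesssim I,\qquad \int m\lambda\kappa z^2\lesssim\sigma I. \tag{14}$$

**Step 5. The multiplier.** Put $n=m\lambda\chi$. By (13),
$$n/Z+|n_x|\lesssim m\lambda h^{-3/4},\qquad |n_\theta|\lesssim m\lambda h^{1/4}\kappa. \tag{15}$$
We multiply $\mathcal Pz$ by $2(mz_x+nf\Pi)$ and integrate. There are three contributions.

(a) Since $m$ depends only on $x$, and $V$ only on $\theta$,
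$$\int2mz_x\,\mathcal Pz=\int m\big[\lambda(z_\theta^2-Vz^2)+(\lambda G+2D)z_x^2\big]+\int m(2c_\theta-G_x)z_x^2.$$
The last integral is $O(\sigma I)$.

(b) By (11),
$$\int2nf\Pi H=\int n\big[\mathcal Q-(z_\theta^2-Vz^2)\big]-\int n_\theta(zq-\psi\Pi).$$
Since $|zq-\psi\Pi|\lesssim z^2+z_\theta^2+h^2z_x^2$, the last integral is $O(\sigma I)$ by (14) and (15).

(c) Integration by parts in $x$ gives
$$\int2nf\Pi\big(Dz_x-(Gz_x)_x\big)=\int2(nD+n_xG)f\Pi z_x+\int2nGfz_x\Pi_x.$$
The first integral on the right is $O(\sigma I)$, because $|nD+n_xG|\lesssim m\lambda h^{5/4}$. For the second, note that
$$2fz_x\Pi_x=ff'(\partial_\theta+2c\,\partial_x)(z_x^2)+(4c_xff'-2ff'')z_x^2,$$
and that $-(ff')'-2ff''=3f^{p+1}-f'^2$. So the second integral equals
$$\int nG(3f^{p+1}-f'^2)z_x^2-\int ff'\big[(nG)_\theta+2(nGc)_x-4nGc_x\big]z_x^2.$$
By (15), the square bracket is $O(m\lambda h^{9/4})$, so it contributes $O(\sigma I)$. Also $3f^{p+1}-f'^2\ge-\frac12$.

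Add (a), (b) and (c). Use (12) for $\mathcal Q$, and use (14) for the remaining term $m\lambda\kappa Vz^2$. This gives
$$\int2(mz_x+nf\Pi)\,\mathcal Pz\ \ge\ \int m\Big[\lambda\big(\kappa z_\theta^2+\tfrac12\chi\Pi^2+\tfrac14Gz_x^2\big)+2Dz_x^2\Big]-C\sigma I.$$
Now $\Pi^2=\chi\Pi^2+\kappa\Pi^2$ and $\kappa\Pi^2\lesssim\kappa z_\theta^2+h^2z_x^2+\kappa z^2$. Hence the right side is $\gtrsim I$ when $\sigma$ is small. On the left, $|mz_x+nf\Pi|\le mh^{-1}(h|z_x|+|\Pi|)$. Cauchy–Schwarz, (14) and $\kappa\ge h^2$ give
$$\int m\lambda h^2(z^2+z_x^2+z_\theta^2)\lesssim I\lesssim\int m\lambda^{-1}h^{-2}|\mathcal Pz|^2. \tag{16}$$
For large $\lambda_0$, the error in (10) is absorbed by the left side. We fix such a $\lambda_0$. We may then replace $\mathcal Pz$ in (16) by $\mu^{-2}\gamma^{-1}r^{d-2}L\varphi$.

**Step 6. Return to $\varphi$.** Each of $h,\mu,\gamma,|J|,\lambda$ and $m(x)/\omega(t)^2$ lies between two powers of $t$. Also $z^2\,dr=\gamma^{-2}r^{d-3}\varphi^2\,r^{d-1}dr$, and $r\le1$. So (16) gives, for some $b>0$,
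$$\|t^b\omega r^d\varphi\|_{L^2L^2}\le\|t^{-b}\omega L\varphi\|_{L^2L^2}. \tag{17}$$
Increase $b$ so that $|W|\le t^{-b}$. Split at $r=t^b$ and use Hardy's inequality $\|\varphi/r\|_{L^2}\le\|\nabla\varphi\|_{L^2}$. At each time this gives
$$\|W\varphi\|_{L^2}\le\|\varphi\|_{H^1}+t^{-b(d+1)}\|r^d\varphi\|_{L^2}.$$
The free energy estimate is $\|\varphi(t)\|_{H^1}\le2\int_t^{t_0}\|\Box\varphi(s)\|_{L^2}\,ds$. Take $a=b(d+2)$. Since $t^a\omega$ is increasing,
$$\|t^a\omega\varphi\|_{L^2H^1}\le2t_0\Big(\|t^a\omega L\varphi\|_{L^2L^2}+\|t^a\omega\varphi\|_{L^2H^1}+\|t^b\omega r^d\varphi\|_{L^2L^2}\Big).$$
Together with (17), this proves (8) for small $t_0$. ∎

## 5. Correcting the approximate solution

Fix $Z'\in(1,Z_*)$ and a smooth cutoff $\zeta=\zeta(Z)$ that equals $1$ for $Z\le Z'$ and is supported in $Z<Z_*$. Put $\Omega'=\Omega\cap\{Z<Z'\}$.

Since $F$ is flat on $\Omega$, we can let $\lambda$ grow so slowly that
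$$\|\zeta F(t)\|_{H^s}=O(\omega(t)^2)\quad\text{for every }s. \tag{18}$$
Indeed, choose widely spaced negative numbers $x_j\downarrow-\infty$ such that $\|\zeta F(t)\|_{H^j}\le t^{\lambda_0+j}$ for $\log t\le x_j$. Then take $\lambda\le\lambda_0+j$ on $[x_{j+1},\infty)$. Fix this $\lambda$ and the corresponding $a$.

For $s\in\mathbb Z$ and $b\in\mathbb R$, let $X^s_b$ be the space of real radial distributions with finite norm
$$\|g\|_{s,b}=\|t^{-b}\omega^{-1}g\|_{L^2H^s}.$$
All constants below are independent of small $t_0$.

**Lemma 8.** *For small $t_0$ there is a linear map $g\mapsto w_g$ on $X^0_a$, with real radial values, such that $Lw_g=g$ in $\Omega'$ and*
$$\|w_g(t)\|_{H^{s+1}}\le C_st^{-C_s}\omega(t)\|g\|_{s,a},\qquad s=0,1,2,\dots \tag{19}$$

*Proof.* Duality gives a rough solution. Cutting it off creates a source outside $\Omega'$, and we are free to smooth that source.

*A rough solution.* For $G_0\in X^{-1}_a$ and radial $\varphi\in C_c^\infty(\Omega)$, estimate (8) gives
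$$\Big|\iint G_0\varphi\,dt\,dy\Big|\le\|G_0\|_{-1,a}\,\|t^{-a}\omega L\varphi\|_{L^2L^2}.$$
Apply the Riesz representation theorem on the closure of the set of functions $t^{-a}\omega L\varphi$. Since $L$ is symmetric and commutes with rotations, we obtain a linear map
$$T:X^{-1}_a\to X^0_{-a},\qquad \|T\|\le1,\qquad LTG_0=G_0\ \text{ in }\Omega.$$

*Cutting off.* For $\tilde w=TG_0$, we have
$$(\Box+\zeta W)(\zeta\tilde w)=\zeta G_0+R\tilde w,\qquad R=[\Box,\zeta]-\zeta(1-\zeta)W. \tag{20}$$
The operator $R$ vanishes on $\Omega'$. It has the form $Rw=\partial_t(2\zeta_tw)+R_1w$, where $R_1$ is a first-order operator in $y$.

Let $E$ be the free Duhamel operator, and define $B=ER$ by the second formula below:
$$Eg(t)=\int_0^t\frac{\sin\big((t-t')\sqrt{-\Delta}\big)}{\sqrt{-\Delta}}\,g(t')\,dt',\qquad Bw=\partial_tE(2\zeta_tw)+ER_1w.$$
The weight $t^b\omega$ is increasing near $0$, and every derivative of the coefficients of $R$ is bounded by a power of $1/t$. Hence
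$$\|Eg(t)\|_{H^{s+1}}\le C_{s,b}\,t^b\omega\,\|g\|_{s,b},\qquad \|Bw(t)\|_{H^s}\le C_{s,b}\,t^{b-C_s}\omega\,\|w\|_{s,b}. \tag{21}$$
The $L^2$ norm of $\tilde w$ over $\{t<\tau\}$ is $O(\tau^N)$ for every $N$. So (20) remains true across $t=0$ after extension by zero. Uniqueness for the free wave equation gives
$$\zeta\tilde w=E\zeta(G_0-W\zeta\tilde w)+B\tilde w. \tag{22}$$

*Smoothing.* Let $S$ act at time $t$ as the Fourier projection onto frequencies at most $t^{-K}$. The maps
$$1-S:X^0_b\to X^{-1}_{b+K},\qquad S:X^0_b\to X^s_{b-Ks}\quad(s\geq0)$$
are bounded. By (21), we can fix $K$ so large that
$$\mathcal K=WB(1-S)T:X^{-1}_a\to X^{-1}_{a+1}$$
is bounded. Its norm on $X^{-1}_a$ is then $O(t_0)$. For small $t_0$, define
$$G_0=(1-\mathcal K)^{-1}g,\qquad \tilde w=TG_0,\qquad w_g=\zeta\tilde w-B(1-S)\tilde w.$$
Then $G_0-W\zeta\tilde w=G_0-\mathcal KG_0-Ww_g=g-Ww_g$. So (22) becomes
$$w_g=E\zeta(g-Ww_g)+BS\tilde w. \tag{23}$$
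Applying $\Box$ shows that $Lw_g=g$ in $\Omega'$.

By construction, $\|w_g\|_{0,-C}\lesssim\|g\|_{0,a}$. By (21), the term $BS\tilde w$ satisfies the bound (19) for every $s$. Since $E$ gains one derivative, (19) follows from (23) by induction on $s$. ∎

### Proof of Theorem 2

Put $\mathcal N(w)=(U+w)^p-U^p-Ww$, a polynomial in $w$ with no constant or linear term. Consider the map
$$g\longmapsto-\zeta F-\mathcal N(w_g)$$
on the closed unit ball of $X^d_a$. The space $H^d(\mathbb R^d)$ is an algebra. For $g,g'$ in the ball, (19) therefore gives
$$\|\mathcal N(w_g)-\mathcal N(w_{g'})\|_{d,a}\le C\,\|t^{-C}\omega\|_{L^2(0,t_0)}\,\|g-g'\|_{d,a}.$$
This Lipschitz constant tends to $0$ with $t_0$. By (18), so does $\|\zeta F\|_{d,a}$. For small $t_0$, the map is thus a contraction of the ball. Let $g$ be its fixed point, and put $w=w_g$ and $u=U+w$. In $\Omega'$,
$$\Box u+u^p=F+Lw+\mathcal N(w)=0.$$

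If $g\in X^s_a$ with $s\ge d$, then (18), (19) and $g=-\zeta F-\mathcal N(w)$ give $g\in X^{s+1}_a$. Hence $\|w(t)\|_{H^s}=O(t^N)$ for all $s$ and $N$. The equation then shows that $u$ is smooth in $(t,y)$ on $\Omega'$. It is real and radial. By (6),
$$u(t,0)=\rho(t,0)\big(f(\theta(t,0))+o(1)\big),\qquad \rho(t,0)\asymp t^{-2\beta/(p-1)}.$$
The function $\theta(t,0)$ is continuous and tends to infinity as $t\to0$. So $u(t,0)$ is unbounded as $t\to0$.

Fix $t_1\in(0,t_0)$. Multiply $(u,-\partial_tu)(t_1,\cdot)$ by a radial cutoff that equals $1$ on $|y|\le t_1$ and is supported in $|y|<Z't_1$. This gives real radial data in $C_c^\infty$. By finite speed of propagation, a global smooth solution with these data would equal $u(t_1-t,y)$ for $0\le t<t_1$ and $|y|\le t_1-t$. It would be unbounded near $(t_1,0)$, which is impossible. ∎

### Proof of Theorem 1

By Proposition 4, there is $p_0$ such that profiles exist for $d=4$ and $d=5$ whenever $p\ge p_0$. Theorem 2 gives radial blow-up data in these two dimensions.

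For $d>5$, regard the four-dimensional data as functions on $\mathbb R^d$ that do not depend on the last $d-4$ variables. Cut them off outside $|y|\le t_1$. By finite speed of propagation, a global smooth solution would agree with the four-dimensional solution in the cone $|y|\le t_1-t$, $t<t_1$. This gives the same contradiction, with the same $p_0$. ∎

### Proof of Corollary 3

Let $\ell=1+\varepsilon$. Suppose that $1<\beta<k/(\ell+\sqrt\ell)$ and that $Pv'=Q$ has a smooth odd solution $v:\mathbb R\to(-1,1)$. Under this hypothesis, [SWZ2] proves the following.

- The solution satisfies $v<Z$ and $Zv<1$ for $Z>0$, and $P(Z,v(Z))$ has a single positive zero, which is simple [SWZ2, Remark 2.2]. Since $P(1,v(1))<0$ and $v'(0)=\beta\ell/d<1$, conditions (P1) and (P2) hold.
- Lemma 5 holds when the coefficients in $\mathcal R$ are taken to be smooth even functions on $\mathbb R$ [SWZ2, Proposition 2.4]. The operator there is $-\rho_0^2\mathcal A$, up to a constant factor.

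Our proof of Theorem 2 used analyticity only in Lemma 5, so it applies to such a $v$. Solutions of this kind exist for $d=4$, $p\ge29$ and for $d=5$, $p\ge17$ (see [SWZ1] and [SWZ2, §1.1]). They also exist for $(d,p)=(4,7)$ by [BC, Theorem 1.1], whose proof is computer-assisted. Higher dimensions follow as in the proof of Theorem 1. ∎

In particular, real-valued blow-up holds under exactly the hypothesis of the complex-valued theorem [SWZ2, Theorem 1.1], as the authors of that paper conjectured.
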